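\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\rz}{\mathbb R}
\newcommand{\calA}{\mathcal A}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calT}{\mathcal T}
\newcommand{\calW}{\mathcal W}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\sR}{\mathsf R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\spk}[1]{\langle#1\rangle}

\begin{document}

\title[Weyl asymptotics with global projection conditions]
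{Sharp Weyl asymptotics for boundary problems\\ with global projection conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weyl's law with the sharp remainder is proved for every self-adjoint realization of an elliptic system of order $d$, on a compact manifold with boundary, whose domain lies in $H^d$. The boundary condition need not be local or even pseudodifferential, and the operator need not be semibounded. For global projection conditions, in particular for those of Atiyah, Patodi and Singer, the counting function is shown to have a two-term expansion as soon as the periodic billiard trajectories have measure zero. The proofs rest on commutator identities which control the resolvent down to the scale of unit spectral intervals. No parametrix for the wave equation is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The distribution of eigenvalues is among the oldest subjects in the theory of elliptic boundary problems. Let $A$ be a formally self-adjoint elliptic differential operator of order $d$ in a vector bundle over a compact $n$-dimensional manifold with boundary. Let $N(\mu)$ be the number of eigenvalues in $(0,\mu^d]$ of a self-adjoint realization. The two central statements are the sharp Weyl law
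\begin{equation}\label{eq:i1}
 N(\mu)=c_0\mu^n+O(\mu^{n-1})
\end{equation}
and, when periodic trajectories are exceptional, the formula conjectured by Weyl,
\begin{equation}\label{eq:i2}
 N(\mu)=c_0\mu^n+c_1\mu^{n-1}+o(\mu^{n-1}).
\end{equation}
For scalar operators on closed manifolds they are due to H\"ormander \cite{Ho} and Duistermaat--Guillemin \cite{DG}. The Laplacian on a manifold with boundary was treated by Seeley \cite{Se78} and Ivrii \cite{Iv80}. For higher orders and systems with \emph{differential} boundary conditions see M\'etivier \cite{Me}, Ivrii \cite{Iv98,Iv16} and Safarov--Vassiliev \cite{SV}.

Many elliptic operators admit no local elliptic boundary condition. One then has to use nonlocal ones, such as the spectral condition of Atiyah, Patodi and Singer \cite{APS} or, more generally, the global projection conditions of Schulze \cite{Sch}. For these the resolvent is well understood along rays that stay away from the spectrum. Grubb and Seeley \cite{GS} expanded its trace for the APS problem, and Seiler \cite{Sei} has built a calculus which gives such expansions in any order. However, expansions along fixed rays imply neither \eqref{eq:i1} nor \eqref{eq:i2}. For pseudodifferential boundary problems Grubb \cite{Gr78,Gr96} obtained remainders $O(\mu^{n-\theta})$ with $\theta<1$. For general semibounded realizations with domain in $H^d$, Bandara, Goffeng and Saratchandran \cite{BGS} obtained the leading term. We know of no proof of \eqref{eq:i2} even for the Dirac operator with the APS condition on a general manifold.

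In this paper we prove that
\begin{itemize}
\item[i)] \eqref{eq:i1} holds for \emph{every} self-adjoint realization with domain in $H^d$ (Theorem \ref{thm:sharp});
\item[ii)] \eqref{eq:i2} holds for every self-adjoint realization with a global projection condition, provided the periodic billiard trajectories have measure zero (Theorem \ref{thm:two}). In mollified form it holds with no dynamical assumption (Theorem \ref{thm:moll}).
\end{itemize}
The projections in ii) are lower triangular, as in \cite{Sei}. This is no restriction for $d=1$. For $d>1$ and non-triangular projections we prove only i). The classical two-term theorem for systems, as stated in \cite[Section 2]{CFLV}, also assumes semiboundedness, characteristics of constant multiplicity, and that trajectories with infinitely many reflections in finite time are exceptional. We use none of these hypotheses.

Let us describe the method. Near each point, the principal parts of $A$ and of the projection are homogeneous under the dilations centered at that point. Commuting the resolvent with the generators of these dilations yields an Euler differential equation for its traces. The error in this equation remains small until $\lambda^{1/d}$ is at distance $1$ from the real axis. That homogeneity can replace a parametrix is an idea of Ivrii \cite{Iv80}, and M\'etivier \cite{Me} used the resolvent to reach sharp remainders. Our differential inequality is modelled on Mourre's \cite{Mo}.

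The nonlocal condition causes errors of its own, since its symbol is singular at $\xi'=0$. They are of exactly the critical size. We show that they are nevertheless negligible. In dimension two this depends on the principal limit symbol introduced in \cite{Sei}.

For ii) we consider the semiclassical measure, in the sense of G\'erard \cite{Ge}, of the resolvent \emph{kernel}. It is carried by pairs of points of which the first lies in the future of the second. Without periodic trajectories it is therefore singular to its transpose, and this forces the eigenvalues to be evenly distributed. To produce trajectories we apply a theorem of Smirnov \cite{Sm} in the compressed cotangent bundle of Melrose and Sj\"ostrand \cite{MS}. Density bounds were used to handle singular flows in semiclassical limits in \cite{AFFGP}.

The paper is organized as follows. Section \ref{sec:2} fixes the setting, and Section \ref{sec:3} derives the Euler equation. In Section \ref{sec:4} we estimate the density of states and the nonlocal errors. Sections \ref{sec:5} and \ref{sec:6} contain the proofs of i) and ii), followed by the example of Dirac type operators.

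\section{Realizations and their resolvents}\label{sec:2}

\subsection{Global projection conditions}

Let $M$ be a smooth compact manifold of dimension $n\ge2$ with boundary $Y$, equipped with a positive density, and let $E$ be a hermitian bundle. Let $A$ be a formally self-adjoint elliptic differential operator of order $d\ge1$ in $E$, with principal symbol $a$. We fix a collar $Y\times[0,1)$ with coordinates $(x',x_n)$. After moving a positive factor from the density to the metric of $E$, we may assume that both are products there. Let $\rho$ be a boundary defining function equal to $x_n$ on the collar. We write
$$\gamma_ju=\partial_{x_n}^ju|_Y,\qquad \gamma=(\gamma_0,\ldots,\gamma_{d-1})^t.$$
Denote by $\calT^k$ the space of matrices $(L_{ij})_{0\le i,j<d}$ of classical pseudodifferential operators in $E|_Y$ such that $L_{ij}$ has order at most $i-j+k$ and vanishes for $j>i$.

\begin{definition}
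A \emph{global projection condition} is an idempotent $\Pi\in\calT^0$. The realization $A_\Pi$ acts like $A$ on $\{u\in H^d(M,E)\mid\Pi\gamma u=0\}$.
\end{definition}

\begin{remark}\upshape
The conditions in \cite[Section 7.2]{Sei} read $\Pi S\gamma u=0$ with a further triangular matrix $S$. They reduce to the above form. Indeed, the ellipticity assumed there implies that $\Pi_{jj}S_{jj}$ maps onto the range of $\Pi_{jj}$. So there are pseudodifferential operators $C_j$ with $\Pi_{jj}S_{jj}C_j=\Pi_{jj}$. With $C=\mathrm{diag}(C_j)\Pi$ we get $\Pi SC=\Pi+F$, where $F=\Pi F\Pi$ is strictly lower triangular. Then $C(1+F)^{-1}\Pi S\in\calT^0$ is an idempotent with the same kernel as $\Pi S$.
\end{remark}

Except in Section \ref{sec:5.2}, we assume that $A_\Pi$ is \emph{self-adjoint}, and we denote its eigenvalues by $\lambda_j$. By the closed graph theorem and the surjectivity of $\gamma$,
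$$\|u\|_{H^d}\lesssim\|Au\|_{L^2}+\|u\|_{L^2}+\sum_j\|(\Pi\gamma u)_j\|_{H^{d-j-1/2}},\qquad u\in H^d.$$
Tangential difference quotients give higher regularity in the usual way:
\begin{equation}\label{eq:reg}
 \|u\|_{H^{t+d}}\lesssim\|Au\|_{H^t}+\|u\|_{L^2},\qquad u\in\mathrm{dom}\,A_\Pi,\quad t\in\mathbb N_0.
\end{equation}

\subsection{Parameter-dependent norms}

Throughout,
$$\lambda=\mu^dz,\quad z=1+is,\quad h=1/\mu,\quad P=h^dA,\quad R=(A_\Pi-\lambda)^{-1},\quad \sR=\mu^dR.$$
Estimates, and the word ``bounded'', are meant uniformly for large $\mu$ and for $s$ in a bounded interval $(0,s_0]$. From now on $H^t$ carries the norm $\|u\|_t=\|u\|_{L^2}+h^t\|u\|_{H^t}$. Let $\Omega$ be the spectral projection of $h^dA_\Pi$ for $[-2,2]$, and put $\sR^\flat=\Omega\sR$, $\sR^\sharp=(1-\Omega)\sR$. The rank of $\Omega$ is $O(\mu^n)$. By \eqref{eq:reg} and interpolation, the maps
\begin{equation}\label{eq:map}
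 \Omega:L^2\to H^t,\qquad s\sR:H^t\to H^{t+d},\qquad \sR^\sharp:H^t\to H^{t+d}
\end{equation}
are bounded.

Let $\spk{D'}=(1+\Delta_Y)^{1/2}$ with a connection Laplacian $\Delta_Y$. For $t\ge d$ let $\calH^t$ be the space of Cauchy data with the norm given by
$$\|\varphi\|^2=\sum_{j<d}h^{2j+1}\|(1+h\spk{D'})^{t-j-1/2}\varphi_j\|_{L^2}^2.$$
Then $\gamma:H^t\to\calH^t$ is bounded. Fix a smooth function $0\le\eta\le1$ with $\eta=1$ on $[0,\frac12]$ and $\eta=0$ near $[1,\infty)$. The operator
$$\calE\varphi=\sum_{j<d}\frac{x_n^j}{j!}\,\eta\big(x_n(\mu+\spk{D'})\big)\varphi_j$$
is a bounded right inverse of $\gamma$, and $\calE\varphi$ is supported in $\{\rho\le h\}$. Since the entries of $L\in\calT^0$ have nonnegative nominal order, $L$ is bounded on $\calH^t$. This is where triangularity matters.

Put $K=\calE-R(A-\lambda)\calE$. Then $sK:\calH^t\to H^t$ is bounded. As $v-\calE\Pi\gamma v$ lies in the domain of $A_\Pi$,
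\begin{equation}\label{eq:solve}
 v=R(A-\lambda)v+K\Pi\gamma v,\qquad v\in H^d.
\end{equation}

\subsection{Commutators with the resolvent}

Fix a connection $\nabla$ on $E$. Let $X$ be a product of smooth functions $\phi$ and of derivatives $\nabla_V$ along vector fields tangent to $Y$. Then $\gamma X=X_\partial\gamma$ with a lower triangular matrix $X_\partial$ of differential operators. If $V=V'+V^n\partial_{x_n}$ with $V'$ tangential, Leibniz' rule gives, modulo $\calT^{-1}$,
\begin{equation}\label{eq:Xb}
\begin{split}
 \phi_\partial&\equiv\phi|_Y,\\
 ((\nabla_V)_\partial\varphi)_j&\equiv\nabla_V\varphi_j+j(\partial_{x_n}V^n)\varphi_j+j\nabla_{\partial_{x_n}V'}\varphi_{j-1}.
\end{split}
\end{equation}
Hence $[\Pi,\phi_\partial]\in\calT^{-1}$ and $[\Pi,(\nabla_V)_\partial]\in\calT^0$. Inserting $v=XRf$ in \eqref{eq:solve}, with $f$ smooth, we obtain
\begin{equation}\label{eq:comm}
 [X,R]=R[A,X]R+K[\Pi,X_\partial]\gamma R.
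\end{equation}

Let $\kappa=1$ if $n\ge3$ and $\kappa=2$ if $n=2$, and set $\Lambda=h+\spk{D'}^{-\kappa}$. Then
\begin{equation}\label{eq:Lambda}
 h\Lambda^{-1}\quad\text{and}\quad\Lambda^{-1}[\Pi,\phi_\partial]\quad\text{are bounded on }\calH^t.
\end{equation}
In fact, the off-diagonal part of $[\Pi,\phi_\partial]$ has norm $O(h)$. The diagonal entries $[\Pi_{jj},\phi]$ have order $-1$. For $n=2$ they have order $-2$, because a symbol homogeneous of degree $0$ in one variable is locally constant in it.

Weyl's law on $Y$ bounds the following trace norms of maps $\calH^{d+n}\to\calH^d$:
\begin{equation}\label{eq:trY}
 \|1\|_{\tr}\lesssim\mu^{n-1},\qquad\|\Lambda\|_{\tr}\lesssim\mu^{n-2},\qquad\|\spk{D'}^{-1}\|_{\tr}\lesssim\mu^{n-2}\log\mu.
\end{equation}
All our estimates will be expressed through the two quantities
\begin{equation}\label{eq:Phi}
 \Phi_B(s)=h^ns\,\|\sR^\flat B\|_{\HS}^2,\qquad
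 \beta(\lambda)=\mu^{2-n}s\,\|K\Lambda:\calH^{d+n}\to H^d\|_{\tr},
\end{equation}
where $B$ is a bounded operator on $L^2$. We write $\Phi=\Phi_1$. By \eqref{eq:trY}, $\beta\lesssim1$. Let $\beta^*(\lambda)$ be the supremum of $\beta$ on the disc about $\lambda$ of radius $c\im\lambda$, with a small fixed $c>0$.

\section{A calculus of words in the resolvent}\label{sec:3}

\subsection{Words and boundary remainders}

\begin{definition}
A \emph{word} of length $m$ and order $-g$ is a product
$$B_0\,Z_1\,B_1\,Z_2\cdots B_{m-1}\,Z_m$$
with all $Z_i=R$. Here $B_0$ is a smooth function, $B_i$ is a differential operator of order at most $k_i\in\{0,\ldots,d\}$, all $B_i$ are independent of $\lambda$, and $g=d\cdot\#\{i\mid Z_i=R\}-\sum k_i$. The span of the words of order $-g$ and length at most $m$ is denoted by $\calW^g_m$.

A \emph{boundary word} is defined in the same way, except that $Z_i=KL_i\gamma$ with $L_i\in\calT^0$ and $k_i=0$ for one or more indices $i<m$. The space $\calG^g_m$ is spanned by the boundary words of
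\begin{itemize}
\item[$(1)$] order $-g-1$ and length at most $m$,
\item[$(2)$] order $-g$ and length at most $m$, with some $L_i$ of the form $[\Pi,\phi_\partial]$,
\item[$(3)$] order $-g$ and length at most $m-1$, with some $L_i\in\calT^{-1}$.
\end{itemize}
\end{definition}

A word or boundary word maps $H^t$ to $H^{t+g}$ with norm $O(\mu^{-g}s^{-m})$. When taking traces we always assume $g\ge n+3$ and $m\ge3$. Then all operators below are of trace class, and the cyclic permutations we make are justified.

\begin{lemma}\label{lem:trace}
Let $W\in\calW^g_m$ and $G\in\calG^g_m$.
\begin{itemize}
\item[a$)$] $\|W\|_{\tr}\lesssim\mu^{n-g}s^{1-m}(1+\Phi)$.
\item[b$)$] Let $B$ be bounded on $L^2$, with $[B,\phi]=O(h)$ for every smooth function $\phi$. Then, for $s\ge h$,
$$|\Tr(B^*WB)|\lesssim\mu^{n-g}s^{1-m}\big(\Phi_B+C_B\,s\,(1+\Phi)\big),$$
where only the constant $C_B$ depends on $B$.
\item[c$)$] If $C$ is bounded on each $H^t$, then $|\Tr(CG)|\lesssim\mu^{n-2-g}s^{-m}(\beta+s\log\mu)$.
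\end{itemize}
\end{lemma}

\begin{proof}
Insert $\sR=\sR^\flat+\sR^\sharp$ in a word and expand. In a term with $j\ge2$ factors $\sR^\flat$, estimate two of them in the Hilbert--Schmidt norm and the other factors by \eqref{eq:map}. This gives the trace norm $O(\mu^{n-g}s^{1-j}\Phi)$. A term with $j\le1$ maps $L^2$ to $H^g$ with norm $O(\mu^{-g}s^{-1})$, and the embedding $H^g\to L^2$ has trace norm $O(\mu^n)$. This proves a).

In b), only the term with $j=m$ remains to be considered. Replacing $B^*B_0$ by $B_0B^*$ costs $O(h)$ times its trace norm. Then estimate $B^*\sR^\flat$ and $\sR^\flat B$ at the two ends in the Hilbert--Schmidt norm. These two norms agree because $\sR^\flat$ is normal.

In c), permute cyclically so that the distinguished factor $KL_i$ comes first. In case (2) the remaining product maps $H^d$ to $\calH^{d+n}$ with norm $O(\mu^{-g}s^{1-m})$, and \eqref{eq:Lambda} and \eqref{eq:Phi} give the claim. In case (1) there is an additional factor $h$, and \eqref{eq:Lambda} applies again. In case (3) use the last estimate in \eqref{eq:trY}.
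\end{proof}

\subsection{Infinitesimal dilations}

Consider a finite family of functions $\phi_j$ and of vector fields $V_j$ tangent to $Y$. Put $X_j=\nabla_{V_j}$ and
$$V_y=\sum_j\phi_j(y)V_j\quad(y\in M),\qquad\calZ W=\sum_j\phi_j[X_j,W].$$
We use two such families, and attach to each a weight $\sigma$:
\begin{itemize}
\item the \emph{interior family}, with $\sigma=\rho$, for which $V_y(y)=0$ and $DV_y(y)=\rho(y)\,\mathrm{id}$ for all $y\in M$;
\item the \emph{boundary family}, with $\sigma=1$, for which $V_y(y)=0$ and $DV_y(y)=\mathrm{id}$ for all $y\in Y$.
\end{itemize}
To construct them, let $\psi$ run through a partition of unity subordinate to charts, and let $\tilde\psi$ be a cut-off in the same chart, equal to $1$ near $\mathrm{supp}\,\psi$. Take for $V_y(x)$ the sum of the fields
$$\psi(y)\tilde\psi(x)\rho(x)\,(x-y)\cdot\partial_x,\qquad\text{respectively}\qquad
\psi(y)\tilde\psi(x)\big((x'-y')\cdot\partial_{x'}+x_n\partial_{x_n}\big),$$
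the second sum running over the boundary charts only.

The field $\sum\phi_jV_j$ is zero for the interior family. For the boundary family we call it $V_0$; it vanishes on $Y$. Taking the divergence on $M$, respectively on $Y$, we find
\begin{equation}\label{eq:div}
 \sum_jV_j\phi_j=-n\rho\ \text{ on }M,\qquad\text{respectively}\qquad\sum_jV_j\phi_j=1-n\ \text{ on }Y.
\end{equation}

Let $\vartheta=d\cdot\lambda\partial_\lambda$. Since $(\vartheta+d)R=d\cdot RAR$, the operator $\vartheta$ maps $\calW^g_m$ to $\calW^g_{m+1}$.

\begin{proposition}\label{prop:dil}
Let $W\in\calW^g_m$. For the interior family,
$$\calZ W-\rho(\vartheta+g)W\in\calW^{g+1}_{m+2}+\calG^g_{m+2}.$$
For the boundary family,
$$\calZ W-(\vartheta+g)W\in\rho\,\calW^g_{m+1}+\calW^{g+1}_{m+2}+\calG^g_{m+2}.$$
\end{proposition}

\begin{proof}
For a product $F$ of order $-g$ write $\calD F=\calZ F-\sigma(\vartheta+g)F$.

\textbf{Step 1:} Let $B$ be a differential operator of order $k$ with principal symbol $b$. The principal symbol of $[\nabla_V,B]$ at $y$ depends linearly on the $1$-jet of $V$ at $y$. If $V(y)=0$ and $DV(y)=c\,\mathrm{id}$, it equals $-c\,\xi\cdot\partial_\xi b=-ckb$. So $\calD B=\calZ B+k\sigma B$ has order $k-1$ for the interior family. For the boundary family the same is true up to a term $\rho B'$ with $B'$ of order $k$.

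\textbf{Step 2:} For both families,
$$L:=\sum_j\phi_{j,\partial}[X_{j,\partial},\Pi]\in\calT^{-1}.$$
Indeed, let $\pi_{ik}$ be the symbol of degree $i-k$ of $\Pi_{ik}$. By \eqref{eq:Xb}, the corresponding symbol of $L_{ik}$ at $y\in Y$ is $\sigma(y)\big(-\xi'\cdot\partial_{\xi'}+i-k\big)\pi_{ik}$. This is zero by Euler's relation.

\textbf{Step 3:} Apply \eqref{eq:solve} to $v=(\calZ R)f$. Using $(A-\lambda)[X_j,R]=[A,X_j]R$ and $\Pi\gamma[X_j,R]=[\Pi,X_{j,\partial}]\gamma R$, we obtain
$$\calZ R=-R(\calZ A)R-KL\gamma R+\sum_j\big(R[A,\phi_j]+K[\Pi,\phi_{j,\partial}]\gamma\big)[X_j,R].$$
Moreover,
$$-R(\calZ A)R-\sigma(\vartheta+d)R=-R(\calD A)R+d\,[R,\sigma]AR.$$
By \eqref{eq:comm} and Steps 1 and 2, $\calD R\in\calW^{d+1}_3+\calG^d_3$. For the boundary family there is in addition a term $R\rho B'R$ with $B'$ of order $d$.

\textbf{Step 4:} For factors $F_i$ of order $-g_i$,
$$\calD(F_1F_2)=(\calD F_1)F_2+F_1\calD F_2+\sum_j[\phi_j,F_1][X_j,F_2]+[F_1,\sigma](\vartheta+g_2)F_2.$$
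By \eqref{eq:comm}, each commutator raises the length by at most one, as does $\vartheta$. A commutator with $X_j$ preserves the order. A commutator with a function either lowers the order by one or inserts a factor $K[\Pi,\phi_\partial]\gamma$. This proves the claim, except for words in $\calW^g_{m+1}$ containing a factor $\rho$, which occur for the boundary family. Moving $\rho$ to the front changes them by elements of $\calW^{g+1}_{m+2}+\calG^g_{m+2}$.
\end{proof}

\subsection{The Euler equation for traces}

Put $p_g(x)=(x+g-n)(x+g-n+1)$.

\begin{corollary}\label{cor:euler}
For $W\in\calW^g_m$ there is a $W'\in\calW^{g+1}_{m+3}$ such that, for $f\in C^\infty(M)$,
$$p_g(\vartheta)\Tr(fW)=\Tr(fW')-(\vartheta+g-n)\Tr\big((V_0f)W\big)+r,$$
where $r$ is holomorphic in $\lambda$ and $|r|\lesssim\mu^{n-2-g}s^{-m-3}(\beta^*+s\log\mu)$. The estimate is uniform in $f$ as long as multiplication by $f$ is bounded on each $H^t$.
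\end{corollary}

\begin{proof}
By cyclicity,
\begin{equation}\label{eq:cyc}
 \Tr(C\calZ W)=-\Tr\Big(\sum_j[X_j,C\phi_j]\,W\Big).
\end{equation}
Take $C=f$. Then \eqref{eq:div} and Proposition \ref{prop:dil} give
\begin{align*}
 (\vartheta+g-n)\Tr(f\rho W)&=\Tr\big(f(W_2+G)\big),\\
 (\vartheta+g-n+1)\Tr(fW)&=\Tr\big(f(\rho W_1+W_2'+G')\big)-\Tr\big((V_0f)W\big),
\end{align*}
with $W_1\in\calW^g_{m+1}$, $W_2,W_2'\in\calW^{g+1}_{m+2}$ and $G,G'\in\calG^g_{m+2}$. Apply $\vartheta+g-n$ to the second identity and use the first one for $W_1$. The function $\Tr(fG')$ is holomorphic, since all other terms are. Its derivative is therefore controlled by Lemma \ref{lem:trace}.c) and Cauchy's estimate.
\end{proof}

\section{The resolvent near the spectrum}\label{sec:4}

Fix an even integer $\ell\ge n+3$ and put $g=\ell d$, so that $R^\ell\in\calW^g_\ell$. For a bounded operator $B$ let
$$\tau_B=h^n\|\spk{h^dA_\Pi}^{-\ell/2}B\|_{\HS}^2.$$
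If $B=\chi$ is a function, Sobolev's embedding gives $\tau_\chi\lesssim\|\chi\|_{L^2}^2$.

Now $\Phi_B(s)$ is the imaginary part of $h^n\Tr(BB^*\sR^\flat)$. The derivatives of this function at $s=1$ are $O(\tau_B)$. So is $h^n\Tr(BB^*(\sR^\sharp)^k)$ for $k\ge\ell$. Hence Taylor's formula at $s=1$ yields
\begin{equation}\label{eq:taylor}
 \Phi_B(s)\lesssim\tau_B+h^n\int_s^1t^{k-2}\,\big|\Tr(BB^*\sR^k)\big|_{z=1+it}\,dt,\qquad k\ge\ell,\quad s\le1.
\end{equation}

\subsection{The density of states}

Let $\chi_\delta=(1+\rho/\delta)^{-1}$ for $0<\delta<1$.

\begin{proposition}\label{prop:dos}
We have $\Phi(s)\lesssim1+h/s$. Moreover, for fixed $\delta$ and $w\ge1$,
\begin{equation}\label{eq:layer}
 \limsup_{\mu\to\infty}\Phi_{\chi_\delta}(wh)\lesssim\delta+\limsup_{\mu\to\infty}\int_w^\mu\beta^*\big(\mu^d(1+ihy)\big)\,\frac{dy}{y^3},
\end{equation}
with a constant independent of $\delta$ and $w$.
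\end{proposition}

\begin{proof}
Let $\chi=1$, or $\chi=\chi_\delta$ with $h\le\delta$. Apply Corollary \ref{cor:euler} to $W=R^\ell$ and $f=\chi^2$, and multiply by $\mu^g$. The left-hand side is $d^2\ell(\ell+1)z^2\Tr(f\sR^{\ell+2})$ plus terms containing $\sR^{\ell+1}$ or $\sR^\ell$. Since $V_0$ vanishes on $Y$, we have $|V_0f|\lesssim f$. So these terms, as well as those containing $V_0f$, are $O(\mu^n(\tau_\chi+s^{-\ell}\Phi_\chi))$. Lemma \ref{lem:trace}.b) and \eqref{eq:taylor} with $k=\ell+2$ now give, for $h\le s\le1$,
\begin{align*}
 \Phi_\chi(s)\lesssim\|\chi\|_{L^2}^2&+\int_s^1\Big(1+\frac h{t^2}\Big)\Phi_\chi(t)\,dt\\
 &+\int_s^1\Big(C_\chi\frac ht\big(1+\Phi(t)\big)+\frac{h^2}{t^3}\big(\beta^*+t\log\mu\big)\Big)dt.
\end{align*}
Note that $\int_h^1(1+h/t^2)\,dt\le2$. For $\chi=1$, Gronwall's lemma gives $\Phi\lesssim1$ on $[h,1]$. The first claim follows because $s\Phi(s)$ increases and $\Phi(s)/s$ decreases. For $\chi=\chi_\delta$ we have $\|\chi\|_{L^2}^2\lesssim\delta$, and Gronwall's lemma gives \eqref{eq:layer}.
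\end{proof}

Since $s\Phi_{\chi_\delta}(s)$ increases and $\beta^*\lesssim1$, the choice $w=\delta^{-1/2}$ shows that
\begin{equation}\label{eq:nomass}
 \lim_{\delta\to0}\ \limsup_{\mu\to\infty}\ \Phi_{\chi_\delta}(s)=0
\end{equation}
whenever $\mu s$ stays in a compact subset of $(0,\infty)$. The rate obtained in this way is $\delta^{1/2}$. In Section \ref{sec:6} we shall need the rate $\delta$, and for this we show that $\beta$ tends to zero.

\subsection{The limit problem and the nonlocal errors}

The boundary problem in the next lemma is the principal limit symbol of \cite[Section 7.2.2]{Sei}.

\begin{lemma}\label{lem:limit}
Let $v\in H^d(\rz_+;L^2(Y,E))$ satisfy $a(x',dx_n)D_t^dv=v$ and $\Pi_{jj}\partial_t^jv(0)=0$ for $j<d$. Then $v=0$.
\end{lemma}

\begin{proof}
Let $\varphi\in\ker\Pi_{jj}$ be smooth. Place $\varphi$ in the $j$-th component and apply $1-\Pi$. This gives the Cauchy data of some $u\in\mathrm{dom}\,A_\Pi$ with $\gamma_ku=0$ for $k<j$ and $\gamma_ju=\varphi$. Construct $u'$ in the same way from $\varphi'\in\ker\Pi_{j'j'}$, where $j+j'=d-1$. In Green's formula for $(Au,u')-(u,Au')=0$ only one term survives. It gives $(a(x',dx_n)\varphi,\varphi')_Y=0$. By density this also holds for $\varphi,\varphi'$ in $L^2$.

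Thus $a(x',dx_n)D_t^d$ is symmetric under the stated boundary conditions. For $c>0$, the function $v(ct)$ satisfies these conditions and has the eigenvalue $c^d$. It is therefore orthogonal to $v$ if $c\ne1$. Let $c\to1$.
\end{proof}

\begin{proposition}\label{prop:beta}
If $\mu\to\infty$ and $\mu s$ stays in a compact subset of $(0,\infty)$, then $\beta(\lambda)\to0$. Consequently,
\begin{equation}\label{eq:layer2}
 \limsup_{\mu\to\infty}\Phi_{\chi_\delta}(h)\lesssim\delta.
\end{equation}
\end{proposition}

\begin{proof}
Choose an orthonormal basis $(e_i)$ of $\calH^d$ in which each $e_i$ has a single nonzero component, a positive multiple of a fixed eigensection of $\spk{D'}$ with eigenvalue $\omega_i$. Put
$$f_i=(P-z)\calE e_i,\qquad\Lambda_i=(h+\omega_i^{-\kappa})(1+h\omega_i)^{-n},\qquad y_i=s\|\sR^\flat f_i\|_{L^2}\lesssim1.$$
By \eqref{eq:map}, $\|sKe_i\|_d\lesssim s+y_i$. Hence $\beta\lesssim s+\mu^{2-n}\sum\Lambda_iy_i$. Fix $\varepsilon>0$ and split the sum in three parts.

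The indices with $1/\varepsilon\le\omega_i\le\varepsilon\mu$ contribute $O(\varepsilon\mu^{n-2})$, by Weyl's law on $Y$.

For $\omega_i>\varepsilon\mu$ we have $\sum\Lambda_i^2\le C_\varepsilon\mu^{n-3}$. As the $f_i$ are supported in $\{\rho\le h\}$,
$$\sum_iy_i^2\lesssim s^2\|\sR^\flat\chi_\delta\|_{\HS}^2=s\mu^n\Phi_{\chi_\delta}(s)\qquad\text{for }h\le\delta.$$
So $\sum y_i^2=o(\mu^{n-1})$ by \eqref{eq:nomass}, and these indices contribute $o(\mu^{n-2})$.

It remains to show that $y_i\to0$ for each fixed $i$. The section $v=s\sR f_i$ is bounded in $H^d$ and satisfies
$$(P-1)v\to0,\qquad\Pi\gamma v=0,\qquad y_i^2\le\|v\|_{L^2}^2=\im(v,f_i).$$
On the collar put $\tilde v(t)=h^{1/2}v(\cdot,ht)$. The correspondingly rescaled $f_i$ are supported in $t\le1$ and converge in $L^2$. The boundary condition becomes
$$\sum_{k\le j}h^{j-k}\,\Pi_{jk}\,\partial_t^k\tilde v(0)=0,\qquad j<d.$$
Passing to the limit in distributions, we see that every weak limit of $\tilde v$ satisfies the hypotheses of Lemma \ref{lem:limit} and so vanishes. Hence $(v,f_i)\to0$.

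Finally, \eqref{eq:layer2} follows from \eqref{eq:layer} by dominated convergence.
\end{proof}

\subsection{Microlocal bounds in the interior}

Let $U$ be a relatively compact open subset of an interior chart, and let $\psi\in C_c^\infty(\rz_+)$ be real. For $b_0\in C_c^\infty(U\times\mathbb S^{n-1})$ with $0\le b_0\le1$, let $B$ be a semiclassical quantization of $b=b_0(x,\xi/|\xi|)\psi(|\xi|)$ whose kernel has compact support in $U\times U$.

\begin{proposition}\label{prop:micro}
$\limsup_{\mu\to\infty}\Phi_B(h)\lesssim\|b_0\|_{L^2}$, uniformly in $b_0$.
\end{proposition}

\begin{proof}
Let $C=BB^*\phi$, where $\phi$ is smooth and equals $1/\rho$ on $U$. Proposition \ref{prop:dil} for the interior family and \eqref{eq:cyc} give
$$\ell d\,\Tr\big(BB^*(z\sR^{\ell+1}+\sR^\ell)\big)=-\Tr(C'\sR^\ell)+\mu^g\Tr\big(C(W+G)\big).$$
Here $W\in\calW^{g+1}_{\ell+2}$, $G\in\calG^g_{\ell+2}$, and $C'=\sum[X_j,C\phi_j]$. The principal symbol of $C'$ is $-(\xi\cdot\partial_\xi+n)b^2$, which contains no derivative of $b_0$. So for small $h$ the Hilbert--Schmidt norms of $B$, $BB^*$ and $C'$ are $O(\mu^{n/2}\|b_0\|_{L^2})$. By Proposition \ref{prop:dos}, $\|\sR^\ell\|_{\HS}\lesssim\mu^{n/2}s^{1/2-\ell}$ for $s\ge h$. Thus \eqref{eq:taylor} with $k=\ell+1$ and Lemma \ref{lem:trace} give, for $h\le s\le1$,
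$$\Phi_B(s)\lesssim\|b_0\|_{L^2}+\int_s^1\frac h{t^2}\Phi_B(t)\,dt+C_B\int_h^1\Big(\frac ht+\frac{h^2}{t^3}(\beta+t\log\mu)\Big)dt.$$
The last integral tends to zero by Proposition \ref{prop:beta}. Apply Gronwall's lemma.
\end{proof}

\section{The sharp remainder estimate}\label{sec:5}

For a self-adjoint realization $\calA$ of $A$, let $N_\pm(\mu)$ be the number of eigenvalues of $\pm\calA$ in $(0,\mu^d]$. Let $a_1\le a_2\le\ldots$ be the eigenvalues of $a$, and put
$$c_0^\pm=(2\pi)^{-n}\int_{T^*M}\#\{j\mid0<\pm a_j(x,\xi)\le1\}\,dx\,d\xi.$$
We write $N=N_+$. Statements on $N_-$ follow by passing to $-A$.

\subsection{Realizations with global projection conditions}

We first need a rough expansion away from the spectrum.

\begin{lemma}\label{lem:rough}
Let $f(x)=\prod_{j=1}^k(x-z_j)^{-1}$ with $k\ge\ell$ and $z_j\notin\rz$. Then
$$\Tr f(h^dA_\Pi)=(2\pi)^{-n}\mu^n\int_{T^*M}\tr f(a)\,dx\,d\xi+O(\mu^{n-1}).$$
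\end{lemma}

\begin{proof}
Extend $A$ slightly across $Y$. Let $Q_j$ be a parameter-dependent parametrix of $\prod_{i\le j}(P-z_i)$, truncated to $M$, and let $Q_0=1$. By the transmission property, $Q_j:H^t\to H^{t+jd}$ is bounded; see \cite{Gr96} or \cite[Section 2]{Sei}. Let $\sR_j$ and $K_j$ denote $\sR$ and $K$ at $z=z_j$. By \eqref{eq:solve}, $Q_j=\sR_jQ_{j-1}+K_j\Pi\gamma Q_j$ modulo rapidly decreasing smoothing operators. Modulo such operators, therefore,
$$Q_k-f(h^dA_\Pi)=\sum_{j=1}^k\sR_k\cdots\sR_{j+1}K_j\Pi\gamma Q_j.$$
Each summand has trace $O(\mu^{n-1})$, by cyclic permutation and the first estimate in \eqref{eq:trY}. Integrating the symbol of $Q_k$ gives the main term.
\end{proof}

\begin{theorem}\label{thm:moll}
Let $A_\Pi$ be self-adjoint. Then $N_\pm(\mu)=c_0^\pm\mu^n+O(\mu^{n-1})$. Moreover, there are constants $c_1^\pm$ such that $r_\pm(\mu)=N_\pm(\mu)-c_0^\pm\mu^n-c_1^\pm\mu^{n-1}$ satisfies
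\begin{equation}\label{eq:moll}
 \int\varphi(t)\,r_\pm(\mu+wt)\,dt=O(\mu^{n-1}w^{-1/2}),\qquad1\le w\le c\mu.
\end{equation}
This holds uniformly for $\varphi$ in a bounded subset of $C_c^\infty(\rz)$, with $c>0$ depending on that subset.
\end{theorem}

\begin{proof}
\textbf{Step 1:} Apply Corollary \ref{cor:euler} with $f=1$, first to $R^\ell$ and then to the resulting $W'$. This produces a $W''\in\calW^{g+2}_{\ell+6}$. Estimate its trace by Lemma \ref{lem:trace}.a) and Proposition \ref{prop:dos}, and use Cauchy's estimate for the first remainder. We obtain
\begin{equation}\label{eq:ode}
 |p_{g+1}(\vartheta)p_g(\vartheta)\Tr R^\ell|\lesssim\mu^{n-2-g}s^{-\ell-5}(1+h/s)(1+s\log\mu).
\end{equation}
On the upper half-plane define
$$F(\lambda)=\dim\ker A_\Pi\cdot\log\lambda+\sum_{\lambda_j\ne0}\Big(\log\Big(1-\frac\lambda{\lambda_j}\Big)+\sum_{k=1}^{\ell-1}\frac1k\Big(\frac\lambda{\lambda_j}\Big)^k\Big).$$
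Then $F^{(\ell)}=-(\ell-1)!\Tr R^\ell$, and $\im F(\mu^d+i0)=-\pi N(\mu)$ as distributions. Let
$$q(x)=(x-n)(x-n+1)^2(x-n+2)\prod_{k=0}^{\ell-1}(x-kd).$$
Then $q(\vartheta)F$ is a constant multiple of $\lambda^\ell p_{g+1}(\vartheta)p_g(\vartheta)\Tr R^\ell$. Since $s\log\mu\lesssim(\mu s)^{1/2}$, \eqref{eq:ode} gives
$$|q(\vartheta)F|\lesssim\mu^{n-1}s^{-\ell-4}\big((\mu s)^{-1/2}+(\mu s)^{-2}\big).$$

\textbf{Step 2:} In the variable $d^{-1}\log\lambda$, the operator $q(\vartheta)$ has constant coefficients and order $\ell+4$. On the ray $s=1$ the right-hand side is $O(\mu^{n-3/2})$, and all roots of $q$ are integers. Integrating one factor at a time, we find a solution $F_0$ of $q(\vartheta)F_0=0$ such that $\vartheta^k(F-F_0)=O(\mu^{n-3/2})$ on this ray for $k\le\ell+3$.

Next integrate along the arcs $|\lambda|=\mathrm{const}$, from the ray towards the real axis. The fundamental solution of $q(\vartheta)$ vanishes to order $\ell+3$ at the origin. Therefore
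$$|F-F_0|\lesssim\mu^{n-1}\big((\mu s)^{-1/2}+(\mu s)^{-2}\big),\qquad0<s\le1.$$
Thus the holomorphic function $\zeta\mapsto(F-F_0)((\mu+w\zeta)^d)$ is $O(\mu^{n-1}w^{-1/2}(\im\zeta)^{-2})$ on bounded subsets of the upper half-plane. Its boundary value is then $O(\mu^{n-1}w^{-1/2})$ as a distribution of order $3$. This proves \eqref{eq:moll} for $N-N_0$ in place of $r_+$, where $N_0(\mu)=-\pi^{-1}\im F_0(\mu^d)$. The function $N_0$ is a finite linear combination of terms $\mu^j\log^k\mu$ with $j,k\in\mathbb N_0$.

\textbf{Step 3:} The bound $\Phi(h)\lesssim1$ implies
\begin{equation}\label{eq:unit}
 N(\mu+1)-N(\mu)\lesssim\mu^{n-1}.
\end{equation}
Take $w=1$ and $\int\varphi=1$ in Step 2. Since $N\lesssim\mu^n$, we get first $N_0=O(\mu^n)$ and then $N=N_0+O(\mu^{n-1})$. The same holds for $N_-$.

Suppose that $N_\pm-c_0^\pm\mu^n$ are not both $O(\mu^{n-1})$. Then
$$N_\pm(\mu)-c_0^\pm\mu^n=(e_\pm+o(1))\,\mu^j\log^k\mu,$$
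where $(e_+,e_-)\ne0$ and $\mu^j\log^k\mu$ grows faster than $\mu^{n-1}$. Apply Lemma \ref{lem:rough} to $f(x)=|x-1-i|^{-2\ell}$ and to $f(-x)$, and integrate by parts. This gives
$$e_+I_++e_-I_-=0=e_+I_-+e_-I_+,\qquad I_\pm=\int_0^\infty f(\pm t^d)\,d(t^j).$$
As $I_+>I_->0$, we get $e_\pm=0$, a contradiction. Hence $N_0=c_0^+\mu^n+c_1^+\mu^{n-1}+O(\mu^{n-3/2})$ for some $c_1^+$. The last term can be absorbed in \eqref{eq:moll}.
\end{proof}

\begin{remark}\label{rem:coeff}\upshape
Take $w\sim\mu$ in \eqref{eq:moll} and use a dyadic partition of unity. For $f\in\mathscr S(\rz)$ this gives
$$\Tr f(h^dA_\Pi)=\sum_{\pm}\sum_{k=0}^1c_k^\pm\mu^{n-k}\int_0^\infty f(\pm t^d)\,d(t^{n-k})+O(\mu^{n-3/2}).$$
So $c_1^\pm$ can be read off from ordinary trace expansions. In particular, $c_1^++c_1^-$ is determined by the second heat coefficient of $A_\Pi^2$.
\end{remark}

\subsection{Arbitrary regular realizations}\label{sec:5.2}

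A self-adjoint realization of $A$ is called \emph{regular} if its domain lies between $H_0^d$ and $H^d$.

\begin{theorem}\label{thm:sharp}
Every regular self-adjoint realization of $A$ satisfies
$$N_\pm(\mu)=c_0^\pm\mu^n+O(\mu^{n-1}).$$
\end{theorem}

The remainder cannot be improved in general, as the Laplacian on a hemisphere shows. The proof needs two lemmas. The first is an IMS localization in the tangential frequency.

\begin{lemma}\label{lem:compare}
Let $\calA$ and $\calA'$ be regular self-adjoint realizations of $A$. Let $I\subset[0,1]$ be a closed interval of length at least $\frac14$, and $I_h$ its $Ch$-neighborhood. If $C$ is large then, uniformly in $I$ and counting multiplicities,
$$\#\big(\mathrm{spec}(h^d\calA)\cap I\big)\le\#\big(\mathrm{spec}(h^d\calA')\cap I_h\big)+O(\mu^{n-1}).$$
\end{lemma}

\begin{proof}
Write $I=[c-r,c+r]$. With a large constant $k$, put
$$\Theta=\tfrac\pi2\,\eta(x_n)\big(1-\eta(h\spk{D'}/k)\big),\qquad\Psi_0=\cos\Theta,\qquad\Psi_1=\sin\Theta.$$
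The $\Psi_i$ are tangential semiclassical operators with scalar principal symbols. So $[P,\Psi_i]:H^d\to L^2$ has norm $O(h)$.

In the spectral subspace of $h^d\calA$ for $I$, consider those $u$ whose Cauchy data are orthogonal to all eigensections of $\spk{D'}$ with eigenvalue at most $k\mu$. They form a subspace $S$ of codimension $O(\mu^{n-1})$. For $u\in S$ we have $\gamma\Psi_0u=0$ and $\gamma\Psi_1u=\gamma u$. Hence $\Psi_0u\in H_0^d\subset\mathrm{dom}\,\calA'$ and $\Psi_1u\in\mathrm{dom}\,\calA$.

By the closed graph theorem, $\|v\|_d\lesssim\|(P-c)v\|+\|v\|$ on $\mathrm{dom}\,\calA$, with $L^2$-norms on the right. As $\Psi_0^2+\Psi_1^2=1$, it follows that
$$\|(P-c)\Psi_0u\|^2+\|(P-c)\Psi_1u\|^2\le(r^2+O(h))\big(\|\Psi_0u\|^2+\|\Psi_1u\|^2\big).$$
The tangential frequencies of $\Psi_1u$ are at least $k\mu/2$, so $k^d\|\Psi_1u\|\lesssim\|\Psi_1u\|_d$. For large $k$ this gives $\|(P-c)\Psi_1u\|\ge\|\Psi_1u\|$. Since $r\le\frac12$,
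$$\|(P-c)\Psi_0u\|^2+\tfrac12\|\Psi_1u\|^2\le(r^2+O(h))\|\Psi_0u\|^2.$$
Thus $\Psi_0$ is injective on $S$. Apply the min-max principle for $(h^d\calA'-c)^2$ to $\Psi_0S$.
\end{proof}

We do not claim that $A$ itself always has a self-adjoint global projection condition. The next lemma provides one after adding a second operator.

\begin{lemma}\label{lem:stable}
Let $A$ have a regular self-adjoint realization $\calA$. Then there is a formally self-adjoint elliptic operator $A''$ of order $d$, with a regular self-adjoint realization $\calA''$, such that $A\oplus A''$ has a self-adjoint realization with a global projection condition.
\end{lemma}

\begin{proof}
We use standard facts from \cite[Chapter VI]{Se69}; see also \cite{BGS}. Let $\mathcal N(x',\xi')$ be the space of Cauchy data of the decaying solutions of $a(x',0,\xi',D_{x_n})v=0$. The Calder\'on projection $C$ of $A$ is a pseudodifferential idempotent with entries of order $i-j$, and its principal symbol has range $\mathcal N$. Call $\Pi$ elliptic for $A$ if its principal symbol maps $\mathcal N$ isomorphically onto its range for all $\xi'\ne0$. In that case $A_\Pi$ is closed, and its adjoint has domain in $H^d$.

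Write Green's formula as $(Au,v)-(u,Av)=(\gamma u,G\gamma v)$. The adjoint of $A_\Pi$ is then given by the projection $G^{-1}(1-\Pi^*)G$. This lies in $\calT^0$, because $G$ is skew-triangular with invertible anti-diagonal. Conjugating $\left(\begin{smallmatrix}0&A_\Pi^*\\A_\Pi&0\end{smallmatrix}\right)$ by a constant rotation, we conclude:
\begin{itemize}
\item[$(*)$] If $A$ has an elliptic global projection condition, then $A\oplus(-A)$ has a self-adjoint one.
\end{itemize}
For $d=1$, apply $(*)$ with $\Pi=C$ and take $A''=-A$.

For $d\ge2$ the matrix $C$ need not be triangular. Let $D$ be a formally self-adjoint Dirac type operator in $E'=E^d\otimes\bigwedge T^*M$, and let $A'=D^d$. An elliptic diagonal condition $\Pi'$ for $A'$ is obtained as follows. Require $\gamma_ju'=0$ for $j<\lfloor d/2\rfloor$. If $d$ is odd, require also that the Calder\'on projection of $D$ annihilates $\gamma_{\lfloor d/2\rfloor}u'$. This condition does not involve $\gamma_{d-1}u'$.

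Let $\iota$ embed $E^d\subset E'$ in the last component of the Cauchy data of $u'$, and let $S=\mathrm{diag}(\spk{D'}^{d-1-j})$. On the Cauchy data $(\varphi,\varphi')$ for $A\oplus A'$ put
$$\widehat\Pi(\varphi,\varphi')=\big(0,\ \Pi'\varphi'+\iota\,SCS^{-1}(\iota^*\varphi'+S\varphi)\big).$$
This is an idempotent. It belongs to $\calT^0$, since all new entries stand in row $d-1$. It is elliptic: on the symbol level, the first summand determines the decaying solution for $A'$, and then the second determines that for $A$. By $(*)$, applied to $A\oplus A'$ and to $A'$, we may take $A''=(-A)\oplus A'\oplus(-A')$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:sharp}$]
Use Lemma \ref{lem:compare} in both directions, for intervals within $O(h)$ of $[2^{-d},1]$, and sum dyadically. This shows that if one regular self-adjoint realization of an operator satisfies the assertion, then all do.

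Let $c>0$. The condition from Lemma \ref{lem:stable} is also self-adjoint for $A\oplus cA''$, once the metric of the second summand is divided by $c$. By Theorem \ref{thm:moll}, the assertion therefore holds for $\calA\oplus c\calA''$. With $c=2^d$ and $c=1$ we get
\begin{align*}
 N(\mu)+N''(\mu/2)&=c_0^+\mu^n+c_0''(\mu/2)^n+O(\mu^{n-1}),\\
 N(\mu/2)+N''(\mu/2)&=(c_0^++c_0'')(\mu/2)^n+O(\mu^{n-1}),
\end{align*}
where $N''$ and $c_0''$ refer to $\calA''$. Subtract and sum dyadically.
\end{proof}

\section{The second term}\label{sec:6}

\subsection{Billiards and the main theorem}

The eigenvalues $a_j$ are locally Lipschitz on $T^*M\setminus0$ and homogeneous of degree $d$. Call a point over the interior \emph{regular} if all $a_j$ are differentiable there. By Rademacher's theorem, the other points form a conic null set. Let
$$\Sigma=\{p\in T^*M\mid 1\in\mathrm{spec}\,a(p)\}.$$
At a regular $p\in\Sigma$, all $a_j$ with $a_j(p)=1$ have the same differential, because they are ordered. Let $H(p)$ be the corresponding Hamilton vector. The field $H$ is bounded, and by Euler's relation its projection to $TM$ is bounded away from zero. If $\pi$ is the orthogonal projection onto $\ker(a(p)-1)$, first order perturbation theory gives, in a unitary frame,
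\begin{equation}\label{eq:pert}
 \pi\,\{a,b\}\,\pi=(Hb)\,\pi\quad\text{at }p,\qquad\text{for scalar }b.
\end{equation}

\begin{definition}
A \emph{ray} is a Lipschitz curve $c:[t_0,t_1]\to\Sigma$, $t_0<t_1$, which lies over the interior for $t_0<t<t_1$ and is such that $c(t)$ is regular and $\dot c(t)=H(c(t))$ for almost all $t$. A \emph{billiard trajectory} is a finite sequence of rays in which the end of each ray and the start of the next either coincide, or lie over the same $x'\in Y$ and have the same restriction to $T_{x'}Y$. A point is \emph{periodic} if some billiard trajectory starts and ends at it.
\end{definition}

For constant multiplicities these are the usual branching Hamiltonian billiards, cf.\ \cite{SV}.

\begin{theorem}\label{thm:two}
Let $A_\Pi$ be self-adjoint, and assume that the cone generated by the periodic points has measure zero in $T^*M$. Then
$$N_+(\mu)=c_0^+\mu^n+c_1^+\mu^{n-1}+o(\mu^{n-1}).$$
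\end{theorem}

The proof is given in the next three subsections. From now on $s=h$.

\subsection{The measure of the resolvent kernel}

Put $u=h^{(n+1)/2}\sR^\flat$. Then $\|u\|_{\HS}^2=\Phi(h)\lesssim1$. Since $u=\Omega u\Omega$, the kernel of $u$ is bounded in all semiclassical Sobolev spaces on $M\times M$. By \eqref{eq:layer2} and interpolation, neither the kernel nor its semiclassical derivatives concentrate at the boundary as $h\to0$.

Every sequence $h\to0$ therefore has a subsequence along which the kernels have a semiclassical measure \cite{Ge} over the interior, with no loss of mass. Taking the fibre trace in the second variable, we get a nonnegative $\mathrm{End}(E)$-valued measure $\mathbf\Gamma$ with
\begin{equation}\label{eq:Gamma}
 \Tr(u^*BuC)\longrightarrow\int c(p)\,\tr\big(b(q)\,d\mathbf\Gamma(q,p)\big).
\end{equation}
Here $C$ quantizes a scalar symbol $c$ of compact support over the interior. The operator $B$, with principal symbol $b$, is either of the same kind or a semiclassical differential operator on $M$.

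Let $\Gamma=\tr\mathbf\Gamma$. As $u^*u=uu^*$, the two marginals of $\Gamma$ coincide; call them $\fm$. Since $(P-1)u=h^{(n+1)/2}\Omega+ihu$ tends to zero in the Hilbert--Schmidt norm,
\begin{equation}\label{eq:supp}
 a(q)\mathbf\Gamma=\mathbf\Gamma=\mathbf\Gamma a(q).
\end{equation}
In particular, $\fm$ is carried by $\Sigma$. By \eqref{eq:layer2} and Proposition \ref{prop:micro},
\begin{equation}\label{eq:m}
 \fm(\{\rho<\delta\})\lesssim\delta,\qquad\text{and $\fm$ vanishes on conic null sets.}
\end{equation}
For the second statement take $\psi(|\xi|)=1$ on $\Sigma$ and $b_0=1$ on a given compact null set, with $\|b_0\|_{L^2}$ arbitrarily small, and use inner regularity. It follows that $\fm$-almost every point is regular.

\begin{proposition}\label{prop:transport}
Let $b=\phi(x)\prod_{i=1}^k\spk{\xi,V_i}$, where $\phi$ is smooth and the $V_i$ are arbitrary vector fields tangent to $Y$. Then, for all $c$ as above,
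$$\int c(p)\,\big(Hb(q)-2b(q)+2b(p)\big)\,d\Gamma(q,p)=0.$$
\end{proposition}

\begin{proof}
Let $B=\phi\prod(-ih\nabla_{V_i})$. The operator $U=1-2ih\sR^*$ is unitary and $U\sR=\sR^*$. Multiplying \eqref{eq:comm} by $U$, we get
$$B\sR-\sR^*B-2ih\,\sR^*B\sR=\sR^*[P,B]\sR+UK[\Pi,B_\partial]\gamma\sR.$$
Multiply by $h^nC$ from the right and take the trace. We have $\|C\|_{\tr}\lesssim\mu^n$ and $\|C\|_{\HS}\lesssim\mu^{n/2}$, and likewise for $CB$ and $h^{-1}[C,B]$. So in the terms below containing two resolvents, $\sR$ may be replaced by $\sR^\flat$ with an error $o(1)$.

The first two terms give
$$2ih^{n+1}\Tr(\sR^*CB\sR)+h^n\Tr([C,B]\sR^*)\longrightarrow2i\int bc\,d\fm.$$
The third term tends to $-2i\int b(q)c(p)\,d\Gamma$.

In a local frame, the principal symbol of $h^{-1}[P,B]$ is $-i\{a,b\}$ plus a commutator with $a$. By \eqref{eq:Gamma}, \eqref{eq:supp} and \eqref{eq:pert}, the first term on the right tends to $-i\int Hb(q)\,c(p)\,d\Gamma$.

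Finally, by \eqref{eq:Lambda} and Leibniz' rule, $\Lambda^{-1}[\Pi,B_\partial]:\calH^{t+k}\to\calH^t$ is bounded. Also $\gamma\sR C:L^2\to\calH^t$ has norm $O(\mu)$ for every $t$. So the last term is $O(h^n\mu\|K\Lambda\|_{\tr})=O(\beta)$, which tends to zero by Proposition \ref{prop:beta}.
\end{proof}

\subsection{From the transport equation to trajectories}

We use Smirnov's decomposition theorem \cite{Sm} in the following form, cf.\ \cite[Theorem 4.10]{Sa}.

\begin{theorem}[Smirnov]\label{thm:smirnov}
Let $\mathbf w$ be a compactly supported finite vector measure on $\rz^k$ with $\mathrm{div}\,\mathbf w=\sigma_0-\sigma_1$, where $\sigma_0$ and $\sigma_1$ are compactly supported probability measures. Then there is a probability measure on rectifiable curves with the following properties. The initial and final points have the laws $\sigma_0$ and $\sigma_1$. The mean of the arclength measures is at most $|\mathbf w|$. Almost every curve has the unit tangent $d\mathbf w/d|\mathbf w|$ almost everywhere.
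\end{theorem}

\begin{proposition}\label{prop:future}
For $\Gamma$-almost all $(q,p)$ there is a billiard trajectory from $p$ to $q$.
\end{proposition}

\begin{proof}
Define $J:T^*M\to\rz^k$ by the following components: $\rho$, an embedding of $M$, and the functions $\spk{\xi,V_i}$, where the $V_i$ generate the vector fields tangent to $Y$. Over the interior, $J$ is an embedding. Over $Y$ it identifies exactly the covectors with the same restriction to $TY$. The field $v=J_*H$ satisfies $1\lesssim|v|\lesssim1$.

Disintegrate $d\Gamma=d\Gamma_p(q)\,d\fm(p)$. For almost every $p$, the probability measure $\Gamma_p$ is carried by regular points. Proposition \ref{prop:transport} applies to all polynomials in $J$, and polynomials are dense in $C^1$ on a ball containing $J(\Sigma)$. Thus, for almost every $p$,
$$\mathrm{div}\,\mathbf w=\delta_{J(p)}-J_*\Gamma_p,\qquad\mathbf w=\tfrac12\,v\,J_*\Gamma_p.$$
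Test this equation with $\varepsilon\varphi((\cdot-J(p))/\varepsilon)$, where $\varphi\in C_c^\infty$ and $\nabla\varphi(0)=v(J(p))$. Letting $\varepsilon\to0$ gives $\Gamma_p(\{p\})=0$.

Theorem \ref{thm:smirnov} now provides nonconstant curves in $J(\Sigma)$ which start at $J(p)$, follow $v$, and whose final point has the law $J_*\Gamma_p$. Parametrize them by arclength, so that $\rho$ is $1$-Lipschitz along them. If $\rho$ vanishes at $j$ different parameter values, the curve has length at least $j\delta$ in $\{\rho<\delta\}$ for small $\delta$. By Fatou's lemma, the mean number of zeros of $\rho$ is at most a constant times
$$\liminf_{i\to\infty}\ i\,\Gamma_p(\{\rho<1/i\}).$$
By Fatou's lemma again and \eqref{eq:m}, this is finite for almost every $p$.

So almost every curve meets the boundary only finitely often. Lift each piece between consecutive meetings to $\Sigma$ and reparametrize it so that $\dot c=H(c)$. As $H$ is bounded, the lift has limits at both ends and is a ray. Consecutive endpoints have the same image under $J$. Hence the pieces form a billiard trajectory.

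The set of pairs joined by a trajectory is the image of a Borel set of curves under the endpoint map. It is thus analytic, hence $\Gamma$-measurable, and the claim follows by integration in $p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}

Let $\Gamma^t$ be the image of $\Gamma$ under $(q,p)\mapsto(p,q)$. By Proposition \ref{prop:future}, the measure $\min(\Gamma,\Gamma^t)$ is carried by pairs which are joined in both directions, hence by pairs of periodic points. By the hypothesis and \eqref{eq:m}, it vanishes. So $\Gamma$ and $\Gamma^t$ are mutually singular.

By cyclicity of the trace in \eqref{eq:Gamma}, $\Gamma^t$ is the measure belonging to $u^*$. Sequences with mutually singular semiclassical measures are asymptotically orthogonal. To see this, split the scalar product by a real symbol $e$ for which $\int e^2d\Gamma+\int(1-e)^2d\Gamma^t$ is small. Since the sequence $h\to0$ was arbitrary,
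\begin{equation}\label{eq:orth}
 \Tr u^2=(u,u^*)_{\HS}\longrightarrow0\qquad(\mu\to\infty).
\end{equation}

Let $\nu_\mu=\mu^{1-n}\sum_{\lambda_j>0}\delta_{\lambda_j^{1/d}-\mu}$. By \eqref{eq:unit}, every sequence tending to infinity has a subsequence $\mu_k$ along which $\nu_{\mu_k}$ converges vaguely. The limit $\nu$ is uniformly bounded on unit intervals. We have
$$\Tr u^2=\int\big(\mu((1+x/\mu)^d-1)-i\big)^{-2}\,d\nu_\mu(x)+O(h),$$
where the integral extends over $0<(1+x/\mu)^d\le2$. The integrand is $O((1+x^2)^{-1})$. Using \eqref{eq:orth} at $\mu_k+t$, we obtain
$$\int(x-\zeta)^{-2}\,d\nu(x)=0\qquad\text{for }\zeta=t+i/d,\quad t\in\rz.$$
By analyticity this holds on the whole upper half-plane. So the Poisson integral of $\nu$ is constant, and $\nu=c\,dx$ for some $c\ge0$.

It follows that the functions $r_k(t)=\mu_k^{1-n}r_+(\mu_k+t)$ satisfy $r_k(t)-r_k(0)\to(c-nc_0^+)t$, locally uniformly in $t$. Insert this in \eqref{eq:moll}, with $\varphi$ even and $\int\varphi=1$. We get
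$$\limsup_{k\to\infty}|r_k(0)|\lesssim w^{-1/2}\qquad\text{for every }w\ge1.$$
Hence $r_k(0)\to0$. This proves $r_+(\mu)=o(\mu^{n-1})$.\qed

\subsection{Example: Dirac type operators}

Let $D$ be a formally self-adjoint operator of Dirac type on a Riemannian manifold $M$. No product structure of $D$ or of the metric is assumed. For both $D$ and $-D$, the set $\Sigma$ is the unit cosphere bundle and the trajectories are reflected geodesics. Those which meet $Y$ tangentially fill a null set, cf.\ \cite[Section 1.3]{SV}. So the hypothesis of Theorem \ref{thm:two} is exactly the condition of \cite{Iv80} for the Laplacian. Under this condition, $N_+$ and $N_-$ have two-term expansions for \emph{every} classical pseudodifferential projection $\Pi$ for which $D_\Pi$ is self-adjoint.

Suppose in particular that the tangential operator of $D$ is self-adjoint, invertible, and anticommutes with Clifford multiplication by the normal. Let $\Pi$ be its positive spectral projection, so that $D_\Pi$ is the self-adjoint APS realization. Let $r$ be the rank of $E$. By \cite{DGK}, the second term of $\Tr e^{-tD_\Pi^2}$ is
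$$\frac r4\,(b_n-1)\,(4\pi t)^{-(n-1)/2}\,\mathrm{vol}(Y),\qquad b_n=\frac{\Gamma(n/2)}{\sqrt\pi\,\Gamma((n+1)/2)}.$$
Let $v_k$ be the volume of the unit ball in $\rz^k$. If the periodic trajectories have measure zero, Theorem \ref{thm:two} and Remark \ref{rem:coeff} give
$$\#\{j\mid|\lambda_j|\le\mu\}=\frac{r\,v_n\,\mathrm{vol}(M)}{(2\pi)^n}\,\mu^n-\frac{1-b_n}4\cdot\frac{r\,v_{n-1}\,\mathrm{vol}(Y)}{(2\pi)^{n-1}}\,\mu^{n-1}+o(\mu^{n-1}).$$

\end{document}
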